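\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{quest}{Question}
\newtheorem*{rem}{Remark}
\newtheorem*{examples}{Examples}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\isom}{\operatorname{Isom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[A dimension-free growth gap]{A dimension-free growth gap for free and cubulated groups of isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ act freely and properly by isometries on a complete Riemannian manifold $X$ with $\Ric\ge -K$. We prove that if $\Gamma$ is a free group, then the bottom of the spectrum satisfies
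$$\sqrt{\lambda_0(X)}\le \sqrt{\lambda_0(\Gamma\backslash X)}+C\sqrt K,$$
where $C$ is an absolute constant, independent of the dimension. The same holds, with $Ck$ in place of $C$, for groups acting freely on a $k$-dimensional CAT(0) cube complex. It follows that in every symmetric space of non-compact type, of any rank, the critical exponent of a discrete free group is at most $\frac12+O((\dim X)^{-1/4})$ times that of a lattice. The proof combines small-set expansion for the ground state diffusion with a pruning lemma for weighted triangles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Gamma$ be a group acting freely and properly by isometries on a complete connected Riemannian manifold $X$. Two numbers measure the size of the action. They are the \textit{critical exponent}
$$\omega(\Gamma)=\limsup_{R\to\infty}\frac{\log\sharp\{g\in\Gamma: d(o,go)\le R\}}{R},$$
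where $o\in X$ is any basepoint, and the \textit{bottom of the spectrum}
$$\lambda_0(\Gamma\backslash X)=\inf\Big\{\textstyle\int|\nabla u|^2:\ u\in C_c^\infty(\Gamma\backslash X),\ \int u^2=1\Big\}.$$
Enlarging the group raises the first and lowers the second. We study how the algebraic structure of $\Gamma$ limits them. Our main theorems assume only a lower bound on Ricci curvature, and we apply them to two classes of spaces:
\begin{itemize}
\item $\mathbf{Sym}=\big\{$symmetric spaces of non-compact type, of any rank, with the metric given by the Killing form$\big\}$;
\item $\mathbf{Neg}=\big\{$universal covers of closed manifolds of negative sectional curvature$\big\}$.
\end{itemize}

Yang \cite[Theorem A]{Yang} proved that a non-elementary group $G$ acting properly with a contracting element contains free sub\textit{semigroups} whose critical exponents approach $\omega(G)$. See \cite{Sk} for discrete subgroups of Lie groups. In \cite[\S1.2]{Yang} he asks under which conditions free sub\textit{groups} have a gap instead. Some condition is needed, since closed hyperbolic $3$-manifold groups have no such gap \cite{Bowen1}. We organize the discussion around three forms of this problem.

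\begin{quest}
\begin{enumerate}
\item By how much can a free group lower the bottom of the spectrum of $X$?
\item How large can a discrete free subgroup of a semisimple Lie group be, compared with a lattice?
\item How much growth can be gained by amalgamating two discrete groups?
\end{enumerate}
\end{quest}

\subsection{The bottom of the spectrum}
An amenable group does not lower the bottom of the spectrum at all. More generally, call $H<\Gamma$ \textit{co-amenable} if $H\backslash\Gamma$ carries a $\Gamma$-invariant mean. Extending work of Brooks \cite{Brooks}, Ballmann, Matthiesen and Polymerakis \cite{BMP} proved that
\begin{equation}\label{amenable}
\lambda_0(H\backslash X)\ge\lambda_0(\Gamma\backslash X),\quad\text{with equality if $H$ is co-amenable in $\Gamma$.}
\end{equation}
For an arbitrary group, Cheng's inequality \cite{Cheng} gives $\lambda_0(X)\le(\dim X-1)K/4$ when $\Ric\ge-K$. Closed hyperbolic manifolds show that the drop can be this large. Our first theorem says that for free groups the dimension of $X$ plays no role.

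\begin{defn}
A group belongs to the class $\mathcal C_k$ if it has a co-amenable subgroup that acts on a CAT(0) cube complex of dimension at most $k$ with amenable point stabilizers.
\end{defn}

\begin{examples}
\begin{enumerate}
\item The class $\mathcal C_1$ contains free groups and free products of amenable groups. It contains all groups with a co-amenable free subgroup, such as surface groups, free-by-cyclic groups and, by virtual fibering \cite{Agol}, closed hyperbolic $3$-manifold groups.
\item The class $\mathcal C_k$ contains the fundamental group of any non-positively curved cube complex of dimension $k$, compact or not.
\end{enumerate}
\end{examples}

\begin{mainthm}[dimension-free spectral bound]\label{SpectralThm}
There is an absolute constant $C$ with the following property. Let $\Gamma$ act freely and properly by isometries on a complete connected Riemannian manifold $X$ with $\Ric\ge-K$, where $K>0$.
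\begin{enumerate}
\item For every action of $\Gamma$ on a CAT(0) cube complex of dimension at most $k$, some point stabilizer $H$ satisfies
$$\sqrt{\lambda_0(H\backslash X)}\le\sqrt{\lambda_0(\Gamma\backslash X)}+Ck\sqrt K.$$
\item If $\Gamma\in\mathcal C_k$, then
$$\sqrt{\lambda_0(X)}\le\sqrt{\lambda_0(\Gamma\backslash X)}+Ck\sqrt K.$$
\end{enumerate}
\end{mainthm}

The letter $C$ denotes this constant throughout the paper.

\begin{rem}
\begin{enumerate}
\item (about the hypotheses) The group need not be finitely generated, and $X$ need not be simply connected. Nothing is assumed about the volume or the injectivity radius of the quotient.
\item (about compact quotients) If $\Gamma$ is free and $\Gamma\backslash X$ is compact, then Bochner's formula already gives $\lambda_0(X)\le K$; see Li and Wang \cite{LiWang} for the sharp statement. That argument uses the ends of $X$. In Theorem \ref{SpectralThm} the manifold $X$ may well be contractible and one-ended.
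\item (about sharpness) A product of $k$ free lattices acts on $X=(\mathbb H^2)^k$ with $K=1$, $\lambda_0(X)=k/4$ and $\lambda_0(\Gamma\backslash X)=0$. So the error term must be at least $\frac12\sqrt{kK}$. We do not know the correct power of $k$.
\item (about the constant) The value of $C$ given by the proof is effective but enormous. By Cheng's inequality, the theorem therefore has content only in high dimensions.
\end{enumerate}
\end{rem}

\subsection{Small free subgroups}
The first gap theorem for free groups is due to Phillips and Sarnak \cite{PS} and concerns classical Schottky groups. Bowen \cite{Bowen2} obtained a positive lower bound on $\lambda_0(\Gamma\backslash X)$ for all free $\Gamma$, provided that $X$ is contractible and has a residually finite uniform lattice with a non-zero $L^2$-Betti number in some degree at least two. His bound comes from a compactness argument and is not explicit.

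Property (T) gives a gap for all discrete subgroups of infinite covolume, by work of Corlette \cite{Corlette}, Leuzinger \cite{Leu1} and Quint \cite{Quint}. For $\mathrm{Sp}(n,1)$ and $\mathrm{SL}_n(\mathbb R)$, these gaps are a vanishing proportion of the exponent of a lattice as $n\to\infty$. For free groups we show that the gap is asymptotically at least one half, in every symmetric space.

For $X\in\mathbf{Sym}$, let $h$ be the volume entropy of $X$. This is the critical exponent of any lattice, and $\lambda_0(X)=h^2/4$.

\begin{mainthm}[growth gap]\label{GapThm}
Let $X\in\mathbf{Sym}$, and let $\Gamma\in\mathcal C_k$ be a discrete torsion-free subgroup of the identity component $\isom_0(X)$. Then $\lambda_0(\Gamma\backslash X)\ge h^2/4-Ckh$, and
$$\omega(\Gamma)\le\frac h2+\sqrt{Ckh}\le\left(\frac12+\frac{\sqrt{2Ck}}{(\dim X)^{1/4}}\right)h.$$
\end{mainthm}

For instance, discrete free subgroups and surface subgroups of $\mathrm{SL}_n(\mathbb R)$ have exponent at most $(\frac12+O(n^{-1/2}))h$. In $\mathrm{Sp}(n,1)$, with the metric rescaled so that lattices have exponent $4n+2$, they have exponent at most $2n+O(n^{3/4})$, whereas Corlette's bound is $4n$.

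The constant $\frac12$ is optimal. Indeed, Coulon, Louvaris, Wise and Yehuda \cite[Theorem B]{CLWY} show that the exponents of the free subgroups of a rank-one lattice have supremum at least $h/2$.

The next corollary concerns amalgams and makes no algebraic assumption on the factors. The criterion of Dal'bo, Otal and Peign\'e \cite{DOP} shows that amalgamation often increases the exponent strictly. Above $h/2$, the increase is always small.

\begin{cor}[amalgams]\label{AmalgamCor}
Let $X\in\mathbf{Sym}$ have rank one, and let $\Gamma=\Gamma_1\ast_{\Gamma_0}\Gamma_2$ be a discrete torsion-free subgroup of $\isom_0(X)$. Then
$$\omega(\Gamma)\le\max\{\omega(\Gamma_1),\ \omega(\Gamma_2),\ h/2\}+\sqrt{Ch}.$$
\end{cor}

In variable curvature we obtain a condition of the kind that Yang asks for. It involves neither property (T) nor $L^2$-Betti numbers, and it allows the pinching to grow with the dimension.

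\begin{cor}[$\mathbf{Neg}$]\label{NegCor}
Let $G$ be the fundamental group of a closed $n$-manifold with sectional curvatures in $[-b^2,-1]$, where $n-1>(2Ckb)^2$. For every proper cocompact action of $G$ on a proper geodesic space, for instance on a Cayley graph,
$$\sup\{\omega(\Gamma):\ \Gamma<G,\ \Gamma\in\mathcal C_k\}<\omega(G).$$
\end{cor}

\subsection{Tools: codimension-one subgroups and pruning}
A subgroup $H$ of a finitely generated group has \textit{codimension one} if the quotient of a Cayley graph by $H$ has at least two ends. Theorem \ref{SpectralThm} follows by induction on $k$ from a statement that holds for every group.

\begin{mainthm}[codimension-one subgroups]\label{CodimThm}
Let $\Gamma$, $X$ and $K$ be as in Theorem \ref{SpectralThm}. Then $\Gamma$ has a finitely generated subgroup $\Gamma'$ such that
$$\sqrt{\lambda_0(H\backslash X)}\le\sqrt{\lambda_0(\Gamma\backslash X)}+C\sqrt K$$
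holds for $H=\Gamma'$ and for every codimension-one subgroup $H$ of $\Gamma'$.
\end{mainthm}

\begin{rem}[on the proof]
Run three independent copies of the ground state diffusion from a common point for a short time. Their endpoints form a random triangle in $X$. The Ricci bound implies that, on average, small sets expand in the links of this system of triangles, at a rate independent of the dimension. We then prune the system until every link is an expander. In the pruned system, a minimal cut produces a set of vertices in which the diffusion stays with probability bounded below. This set gives the required test function.
\end{rem}

The analytic input is the reverse logarithmic Sobolev inequality of Bakry and Ledoux \cite{BL,BGL}. We use it in a semigroup interpolation of the kind familiar from hypercontractivity. The pruning is an equivariant relative of expander decomposition \cite{KVV}. Minimal cuts in $2$-complexes go back to Dunwoody \cite{Dunwoody}, and the division into heavy and light vertices is modelled on the work of Kaufman, Kazhdan and Lubotzky \cite{KKL}.

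\medskip
\noindent\textbf{The structure of this paper.} Section \ref{SecPruning} is combinatorial and Section \ref{SecDiffusion} is analytic; either may be read first. They are combined in Section \ref{SecCodim} to prove Theorems \ref{CodimThm} and \ref{SpectralThm}. Section \ref{SecGrowth} deduces the results on critical exponents.

\section{A pruning lemma}\label{SecPruning}

\subsection{Notations and conventions}
Let $\Gamma$ act freely on a set $V$ with finitely many orbits. Pairs and triples are ordered and may have repeated entries. A set in the argument of a function indicates summation, so that $t(v,S,S')=\sum_{w\in S,\,z\in S'}t(v,w,z)$.

Let $t$ be a $\Gamma$-invariant non-negative function on tuples, let $H<\Gamma$, and let $U$ be an $H$-invariant set of tuples. We write $t_H(U)$ for the sum of $t$ over representatives of the $H$-orbits in $U$. Since the action is free, it can be computed by letting any one entry run over representatives of $H\backslash V$ and the others over $V$. If $t$ is symmetric, then permuting the entries of the tuples in $U$ does not change $t_H(U)$.

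Suppose that a group acts on a connected locally finite graph, freely on the vertices and with finitely many orbits. Then the group is finitely generated, and the graph is equivariantly quasi-isometric to a Cayley graph. So such a graph may be used in the definition of codimension one.

\subsection{Triangle systems}

\begin{defn}[Triangle system]
A \textit{triangle system} on $V$ consists of symmetric $\Gamma$-invariant functions
$$m:V\to(0,\infty),\qquad e:V^2\to[0,\infty),\qquad t:V^3\to[0,\infty)$$
such that each set $N(v)=\{w:e(v,w)>0\}$ is finite, and
$$t(v,w,V)\le e(v,w),\qquad e(v,V)\le m(v),\qquad m_\Gamma(V)=1,\qquad t_\Gamma(V^3)\ge\tfrac9{10}.$$
For $S\subset N(v)$ we put $q_v(S)=e(v,S)/m(v)$.
\end{defn}

\begin{defn}[Diffuse system]
A triangle system is \textit{$(\theta,\varepsilon)$-diffuse} if the following holds. For each $v$ in a set of orbit representatives, let $\mathcal S_v$ be any family of disjoint sets $S\subset N(v)$ with $q_v(S)\le\theta$. Then
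$$\sum_v\sum_{S\in\mathcal S_v}t(v,S,S)\le\varepsilon.$$
\end{defn}

The aim of this section is the following result.

\begin{prop}\label{CutProp}
Let $0<\theta_1\le\theta_0<1$. Suppose that a triangle system on $V$ is both $(\theta_0,10^{-4})$-diffuse and $(\theta_1,10^{-6}\theta_0)$-diffuse. Then $\Gamma$ has a finitely generated subgroup $\Gamma'$ with the following property.

If $H=\Gamma'$, or if $H$ has codimension one in $\Gamma'$, then there is a non-empty set $B\subset V$, consisting of finitely many $H$-orbits, such that
$$e_H(B\times B)\ge\frac{\theta_0\theta_1}{2500}\,m_H(B).$$
\end{prop}

\noindent\textbf{Setup.} We fix such a system and set $\eta_0=1/13$ and $\eta_1=\theta_0/2500$.

\subsection{Pruning}
We allow two operations on the system: deleting an edge, and splitting a vertex into several. The next definition records their outcome.

\begin{defn}[Pattern]
A \textit{pattern} is a symmetric $\Gamma$-invariant set $E\subset\{e>0\}$, together with an equivariant choice of partitions of the sets $E(v)=\{w:(v,w)\in E\}$ into non-empty \textit{blocks}. A triple $(v_1,v_2,v_3)$ \textit{survives} if, for each $i$, the other two entries lie in a common block of $E(v_i)$. We write $t'$ for the function equal to $t$ on surviving triples and to $0$ elsewhere.
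\end{defn}

\begin{lem}[Pruning Lemma]\label{PruningLem}
There is a pattern with $E\ne\emptyset$ such that the following hold for every $v\in V$.
\begin{enumerate}
\item[\textbf{(P1)}] If $i\in\{0,1\}$, $S\subset E(v)$ and $q_v(S)\le\theta_i$, then $t(v,S,S)\le\eta_i\,e(v,S)$.
\item[\textbf{(P2)}] If $w$ lies in a block $A$ of $E(v)$, then $t'(v,w,A)\ge\frac1{12}e(v,w)$.
\item[\textbf{(P3)}] If $S\sqcup S'$ is a block of $E(v)$, then $t'(v,S,S')\ge\frac1{12}e(v,S)\,q_v(S')$.
\item[\textbf{(P4)}] Every block $A$ of $E(v)$ has $q_v(A)>\theta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first arrange (P1). Call $S\subset N(v)$ \textit{$i$-bad} if $q_v(S)\le\theta_i$ and $t(v,S,S)>\eta_ie(v,S)$. For each $i$ and each $v$, choose equivariantly a maximal family of disjoint $i$-bad sets. Let $U$ be the set of pairs $(v,w)$ such that $w$ lies in a set chosen at $v$. By diffuseness,
$$e_\Gamma(U)\le\frac{10^{-4}}{\eta_0}+\frac{10^{-6}\theta_0}{\eta_1}<0.004.$$
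Let $E_0$ consist of the pairs $(v,w)$ with $e(v,w)>0$ such that neither $(v,w)$ nor $(w,v)$ lies in $U$. By maximality, no subset of $E_0(v)$ is bad. So (P1) holds for every pattern with $E\subset E_0$.

There are finitely many such patterns. Choose one that maximizes the score
$$t'_\Gamma(V^3)-\frac14\,e_\Gamma(E)-\frac14\sum_{v\in\Gamma\backslash V}m(v)\sum_{A}q_v(A)^2,$$
where $A$ runs over the blocks of $E(v)$. The pattern with $E=E_0$ and trivial partitions has score at least $0.9-6\cdot0.004-\frac14-\frac14>0$. The empty pattern has score $0$, so the maximizer is not empty.

\textbf{(P2).} Remove from $E$ the orbits of $(v,w)$ and $(w,v)$, and let $j\in\{1,2\}$ be the number of these orbits. A surviving triple is lost only if one of its three sides is removed. So the first term of the score drops by at most $3j\,t'(v,w,V)=3j\,t'(v,w,A)$. The second term rises by $j\,e(v,w)/4$, and the third does not drop. Maximality gives (P2).

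\textbf{(P3).} We may assume that $S$ and $S'$ are non-empty. Replace the block by the two blocks $S$ and $S'$, and do the same along the orbit of $v$. The first term drops by at most $6\,t'(v,S,S')$. The second is unchanged, and the third rises by $\frac12m(v)q_v(S)q_v(S')$. Maximality gives (P3).

\textbf{(P4).} Summing (P2) over $w\in A$ gives $t(v,A,A)\ge\frac1{12}e(v,A)>\eta_0\,e(v,A)$. By (P1), this forces $q_v(A)>\theta_0$.
\end{proof}

\subsection{Minimal cuts}

\begin{proof}[Proof of Proposition \ref{CutProp}]
Take the pattern of Lemma \ref{PruningLem} and form a graph as follows. Its vertices are the pairs $y=(v,A)$, where $A$ is a block of $E(v)$. Each $(v,w)\in E$ is an oriented edge. It starts at $(v,A)$, where $A$ contains $w$, and ends at $(w,A')$, where $A'$ contains $v$. The graph is locally finite, and $\Gamma$ acts freely on its vertices with finitely many orbits.

Let $Y$ be a connected component and let $\Gamma'$ be its stabilizer. Then $\Gamma'$ has finitely many orbits in $Y$, so it is finitely generated. Below, $\sum_y$ denotes a sum over representatives $y=(v,A)$ of the $H$-orbits of vertices of $Y$.

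\textbf{Case 1.} Suppose that $H=\Gamma'$. Let $B$ be the image of $Y$ in $V$. By (P4),
$$e_H(B\times B)\ge\sum_ye(v,A)\ge\theta_0\sum_ym(v)\ge\theta_0\,m_H(B).$$

\textbf{Case 2.} Suppose that $H\backslash Y$ has at least two ends. Then the vertices of $Y$ have an $H$-invariant $2$-coloring in which each color has infinitely many $H$-orbits, while the bichromatic edges form finitely many $H$-orbits. For $y=(v,A)$, let $S_y$ be the set of $w\in A$ for which the edge $(v,w)$ is bichromatic. Among all such colorings, choose one that minimizes
$$W=\sum_ye(v,S_y).$$
The minimum exists because $e$ takes finitely many values. It is positive because $Y$ is connected.

Changing the color of the single orbit $Hy$ gives another such coloring. It changes $W$ by at most $2e(v,A\setminus S_y)-2e(v,S_y)$, so this number is non-negative. By (P4) we conclude that
\begin{equation}\label{half}
q_v(A\setminus S_y)\ge\theta_0/2\qquad\text{for every }y=(v,A).
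\end{equation}

A surviving triple determines three vertices of the graph, pairwise joined by edges. Suppose that they lie in $Y$ and do not all have the same color. Then exactly one of them differs in color from the other two, and we call it the \textit{apex}. Among triples with first vertex $y$, those with apex in the first position have weight $t'(v,S_y,S_y)$. Those with apex in the second position have weight $t'(v,S_y,A\setminus S_y)$. Since $t'$ is symmetric,
\begin{equation}\label{apex}
\sum_yt'(v,S_y,A\setminus S_y)=\sum_yt'(v,S_y,S_y).
\end{equation}

Call $y$ \textit{heavy} if $q_v(S_y)>\theta_1$, and \textit{light} otherwise. Let $B\subset V$ be the image of the set of heavy vertices. It has finitely many $H$-orbits, and
\begin{equation}\label{massB}
m_H(B)\le\sum_{y\text{ heavy}}m(v)\le W/\theta_1.
\end{equation}
By (P1), light vertices are rarely apexes:
\begin{equation}\label{light}
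\sum_{y\text{ light}}t'(v,S_y,S_y)\le\eta_1W.
\end{equation}
Put $W'=\sum_{y\text{ heavy}}e(v,S_y)$. By (P2), (\ref{apex}) and (\ref{light}),
$$\frac W{12}\le\sum_yt'(v,S_y,A)=2\sum_yt'(v,S_y,S_y)\le2(W'+\eta_1W).$$
Hence $W'\ge W/48$. In particular, $B$ is not empty.

Now consider the triples whose first vertex is heavy and whose second vertex is the apex. By (P3) and (\ref{half}), their weight modulo $H$ is
$$\sum_{y\text{ heavy}}t'(v,S_y,A\setminus S_y)\ge\frac{\theta_0}{24}W'\ge\frac{\theta_0}{1152}W\ge2\eta_1W.$$
By (\ref{light}) and symmetry, those with a light apex account for at most $\eta_1W$. The others have their first two entries in $B$. Therefore $e_H(B\times B)\ge\eta_1W$. With (\ref{massB}), this gives $e_H(B\times B)\ge\eta_1\theta_1m_H(B)$, as required.
\end{proof}

\section{Small-set expansion}\label{SecDiffusion}

Let $\Gamma$, $X$ and $K$ be as in Theorem \ref{SpectralThm}. Write $M=\Gamma\backslash X$ and $\lambda=\lambda_0(M)$. We identify functions on $M$ with $\Gamma$-invariant functions on $X$. Let $\Delta=\operatorname{div}\nabla$, and let $P_s=\exp(s\Delta)$ be the heat semigroup.

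\subsection{The ground state diffusion}
There is a smooth function $\phi>0$ on $M$ with $\Delta\phi=-\lambda\phi$; see \cite[Theorem 2.1]{Sul}, and take $\phi=1$ if $M$ is compact. It need not be square-integrable. The vector field $Z=\nabla\log\phi$ is bounded, by the gradient estimate of Cheng and Yau \cite{CY}. This bound depends on the dimension, and we use it only qualitatively. Put
$$\mu=\phi^2\vol,\qquad L=\Delta+2\langle Z,\nabla\,\cdot\,\rangle,\qquad Q_sf=\exp(\lambda s)\,\phi^{-1}P_s(\phi f).$$
Then $Q_s$ is the transition semigroup of the diffusion $(\xi_s)$ with generator $L$, and it is symmetric with respect to $\mu$. The drift is bounded and the Ricci curvature is bounded below, so the diffusion does not explode. Thus each $Q_s(x,\cdot)$ is a probability measure.

We have $L\log\phi=|Z|^2-\lambda$. By It\^o's formula, $\log\phi(\xi_s)$ is integrable and
\begin{equation}\label{entropy}
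\int\log\frac{dQ_s(x,\cdot)}{dP_s(x,\cdot)}\,dQ_s(x,\cdot)=\lambda s+\mathbb E_x\log\frac{\phi(\xi_s)}{\phi(x)}=\int_0^sQ_r|Z|^2(x)\,dr.
\end{equation}

The only quantitative use of the curvature is the \textit{reverse logarithmic Sobolev inequality} \cite[Theorem 5.5.2]{BGL}. For bounded positive $F$ it states that
\begin{equation}\label{RLSI}
a_s\frac{|\nabla P_sF|^2}{P_sF}\le P_s(F\log F)-P_sF\log P_sF,\qquad a_s=\frac{1-\exp(-2Ks)}{2K}.
\end{equation}
It extends to every Borel function with $0\le F\le\phi$ that is not almost everywhere zero. Indeed, apply it to $\min(F,j)+1/j$ and let $j\to\infty$. The left side converges by interior parabolic regularity, and the right side by dominated convergence. Note that $a_s$ is increasing and that $a_s\ge s-Ks^2$.

We define the \textit{defect}
$$D_s=\int_0^sQ_r|Z|^2\,dr-a_s|Z|^2.$$
It is a bounded function on $M$. By (\ref{entropy}) and the case $F=\phi$ of (\ref{RLSI}), it is non-negative. Its two terms may be very large, but we shall see that they nearly cancel on average.

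\begin{lem}\label{GradientLem}
Let $S_1,\dots,S_N\subset X$ be disjoint Borel sets of positive measure, let $s>0$, and put $p_i=Q_s\one_{S_i}$. Then
$$a_s\sum_{i=1}^N\frac{|\nabla p_i|^2}{p_i(1-\log p_i)}\le2+D_s.$$
\end{lem}

\begin{proof}
Fix a point $x$, at which all expressions below are evaluated. Define constants $c_i=(1-\log p_i(x))^{-1}\in(0,1]$ and functions
$$g_i=c_i\one_{S_i}\quad(1\le i\le N),\qquad g_0=1-\sum_{i\ge1}g_i,\qquad u_i=Q_sg_i.$$
We omit the index $0$ if $g_0$ vanishes almost everywhere. Since $\nabla\log P_s(\phi g_i)=Z+\nabla u_i/u_i$, the inequality (\ref{RLSI}) for $F=\phi g_i$ reads
$$a_su_i\Big|Z+\frac{\nabla u_i}{u_i}\Big|^2\le\int g_i\left(\log\frac{g_i}{u_i(x)}+\log\frac{dQ_s(x,\cdot)}{dP_s(x,\cdot)}\right)dQ_s(x,\cdot).$$
Sum over $i\ge0$. We have $\sum u_i=1$ and $\sum\nabla u_i=0$, so the cross terms on the left cancel. By (\ref{entropy}),
$$a_s\sum_{i\ge0}\frac{|\nabla u_i|^2}{u_i}\le\sum_{i\ge0}\int g_i\log\frac{g_i}{u_i(x)}\,dQ_s(x,\cdot)+D_s.$$
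For $i\ge1$ the integral equals $c_ip_i\log(1/p_i)\le p_i$, so these terms add up to at most $1$. For $i=0$ it is at most $u_0\log(1/u_0)\le1$. Finally, $|\nabla u_i|^2/u_i=c_i|\nabla p_i|^2/p_i$ for $i\ge1$.
\end{proof}

\subsection{Expansion of small sets}
From now on we fix the time $\tau$ by
\begin{equation}\label{tau}
2\tau=\frac1{K+\sqrt{K\lambda}},\qquad\text{so that}\quad K\tau\le\tfrac12\quad\text{and}\quad4K\lambda\tau^2\le1.
\end{equation}
We also put $D=\tau^{-1}\int_0^\tau Q_rD_{2\tau-r}\,dr$.

The next lemma concerns two paths that start at $x$, agree up to time $\tau$, and then run independently for a further time $\tau$. It bounds the probability that they end in the same small set.

\begin{lem}\label{ExpansionLem}
Let $x\in X$, $0<\theta<1$ and $0<\gamma\le1$. Let $S_1,\dots,S_N\subset X$ be disjoint Borel sets with $Q_{2\tau}(x,S_i)\le\theta$. Then
$$\sum_iQ_\tau\big[(Q_\tau\one_{S_i})^2\big](x)\le\big(\log\tfrac1\theta\big)^{-\gamma}+6\gamma\,(2+D(x)).$$
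\end{lem}

\begin{proof}
We may discard the sets of measure zero. On $(0,1]$ consider $\Phi(u)=u(1-\log u)^{-\gamma}$. Since $1-\log u\le1/u$, we have $u^2\le\Phi(u)\le u$. Moreover,
$$0\le\Phi''(u)=\frac\gamma{u(1-\log u)^{1+\gamma}}+\frac{\gamma(1+\gamma)}{u(1-\log u)^{2+\gamma}}\le\frac{3\gamma}{u(1-\log u)}.$$
For $0\le r\le\tau$, let $p_i(r,\cdot)=Q_{2\tau-r}\one_{S_i}$. These functions are smooth and positive, and $(\partial_r+L)p_i=0$. As $\Phi$ is bounded, It\^o's formula and localization give
$$\mathbb E_x\sum_i\Phi(p_i(\tau,\xi_\tau))=\sum_i\Phi(p_i(0,x))+\mathbb E_x\int_0^\tau\sum_i\big(\Phi''(p_i)|\nabla p_i|^2\big)(r,\xi_r)\,dr.$$
The left side is at least the sum that we wish to bound. The first term on the right is at most $(\log\frac1\theta)^{-\gamma}$, because $p_i(0,x)\le\theta$ and $\sum_ip_i(0,x)\le1$. By (\ref{tau}) we have $a_{2\tau-r}\ge a_\tau\ge\tau/2$. So Lemma \ref{GradientLem} bounds the integrand by $6\gamma\tau^{-1}(2+D_{2\tau-r}(\xi_r))$. Integrating proves the lemma.
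\end{proof}

\subsection{Averaging the defect}

\begin{lem}\label{FolnerLem}
There is a non-empty relatively compact open set $\Omega\subset M$ with
$$\int_\Omega D\,d\mu\le3\mu(\Omega)\qquad\text{and}\qquad\int_\Omega Q_{2\tau}(x,M\setminus\Omega)\,d\mu(x)\le\frac{\mu(\Omega)}{50}.$$
\end{lem}

\begin{proof}
All integrals in this proof are over $M$. For $f\in C_c^\infty(M)$, integration by parts gives
$$\int|\nabla f|^2d\mu=\int\big(|\nabla(\phi f)|^2-\lambda(\phi f)^2\big)\,d\vol.$$
By the definition of $\lambda$, for each $\varepsilon>0$ there is such an $f$ with $\int f^2d\mu=1$ and $\int|\nabla f|^2d\mu\le\varepsilon^2$. The spectral theorem gives $\iint(f(x)-f(y))^2Q_s(x,dy)\,d\mu(x)\le2s\varepsilon^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{almostinv}
\iint|f(x)^2-f(y)^2|\,Q_s(x,dy)\,d\mu(x)\le2\sqrt{2s}\,\varepsilon.
\end{equation}

In what follows, $O(\varepsilon)$ has an implied constant depending on $\tau$ and $\sup|Z|$. We have
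$$\int(|Z|^2-\lambda)f^2d\mu=\int f^2L\log\phi\,d\mu=-2\int f\langle\nabla f,Z\rangle\,d\mu=O(\varepsilon).$$
By (\ref{almostinv}) and the symmetry of $Q_s$, it follows that $\int(Q_s|Z|^2)f^2d\mu=\lambda+O(\varepsilon)$, uniformly for $0\le s\le2\tau$. Hence
$$\int Df^2d\mu=\frac\lambda\tau\int_\tau^{2\tau}(s-a_s)\,ds+O(\varepsilon)\le4K\lambda\tau^2+O(\varepsilon)\le1+O(\varepsilon).$$
For $\varepsilon$ small enough we obtain
$$\int Df^2d\mu+100\iint|f(x)^2-f(y)^2|\,Q_{2\tau}(x,dy)\,d\mu(x)\le3\int f^2d\mu.$$

Each of these three terms is the integral over $c>0$ of the same term with $f^2$ replaced by $\one_{\{f^2>c\}}$. So the inequality holds for the indicator function of some non-empty level set $\Omega=\{f^2>c\}$. Both terms on the left are non-negative, and the double integral becomes $2\int_\Omega Q_{2\tau}(x,M\setminus\Omega)\,d\mu$. Both assertions follow.
\end{proof}

\section{Codimension-one subgroups}\label{SecCodim}

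\subsection{The main construction}
We now turn the diffusion into a triangle system.

\medskip
\noindent\textbf{Setup.} For $0<\theta<\frac12$, put
$$\Psi(\theta)=\inf_{0<\gamma\le1}\Big\{\big(\log\tfrac1{2\theta}\big)^{-\gamma}+30\gamma\Big\}.$$
Then $\Psi(\theta)\to0$ as $\theta\to0$. We fix the following absolute constants:
\begin{enumerate}
\item $\theta_0<\frac12$ such that $\Psi(\theta_0)\le10^{-4}$;
\item $\theta_1\le\theta_0$ such that $\Psi(\theta_1)\le10^{-6}\theta_0$;
\item $C=\log\big(2500/(\theta_0\theta_1)\big)$, so that $C>1$.
\end{enumerate}

\noindent\textbf{Cells.} Let $\Omega$ be given by Lemma \ref{FolnerLem}. The probability measures $Q_{2\tau}(x,\cdot)$ on $X$ have a jointly continuous density, so they depend continuously on $x$ in total variation. Partition $\Omega$, up to a null set, into finitely many small Borel sets of positive measure, each contained in an evenly covered ball. Let $V$ be the set of their lifts to $X$, which we call \textit{cells}. Since $\Omega$ is relatively compact, we can take the cells so small that
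\begin{equation}\label{cells}
|Q_{2\tau}(x,S)-Q_{2\tau}(x',S)|\le\theta_1
\end{equation}
for all $x,x'$ in a common cell and all Borel sets $S\subset X$. The group $\Gamma$ acts freely on $V$ with finitely many orbits. We identify a set of cells with its union.

\medskip
\noindent\textbf{Weights.} For $R>0$, call two cells \textit{close} if their distance is at most $R$. Each cell is close to finitely many cells. For pairwise close cells, define
\begin{gather*}
m(v)=\frac{\mu(v)}{\mu(\Omega)},\qquad e(v,w)=\frac1{\mu(\Omega)}\int_vQ_{2\tau}(x,w)\,d\mu(x),\\
t(v,w,z)=\frac1{\mu(\Omega)}\int_XQ_\tau(c,v)\,Q_\tau(c,w)\,Q_\tau(c,z)\,d\mu(c).
\end{gather*}
Let $e$ and $t$ vanish on all other tuples. These functions are symmetric and $\Gamma$-invariant. By the symmetry of $Q_\tau$, pairwise close cells satisfy
\begin{equation}\label{star}
t(v,w,z)=\frac1{\mu(\Omega)}\int_vQ_\tau\big[(Q_\tau\one_w)(Q_\tau\one_z)\big]\,d\mu.
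\end{equation}

\begin{lem}\label{SystemLem}
For $R$ large enough, $(m,e,t)$ is a triangle system, and it is $(\theta_i,\Psi(\theta_i))$-diffuse for $i=0,1$.
\end{lem}

\begin{proof}
Clearly $m_\Gamma(V)=1$ and $e(v,V)\le m(v)$. By (\ref{star}) and the semigroup property, $t(v,w,V)\le e(v,w)$.

Choose $x\in\Omega$ at random according to $\mu$, and consider the two paths described before Lemma \ref{ExpansionLem}. By (\ref{star}), as $R\to\infty$ the number $t_\Gamma(V^3)$ increases to the probability that both paths end over $\Omega$. By Lemma \ref{FolnerLem}, this probability is at least $1-2/50$. So $t_\Gamma(V^3)\ge9/10$ for large $R$.

For each orbit representative $v$, let $\mathcal S_v$ be a family of disjoint sets $S\subset N(v)$ with $q_v(S)\le\theta_i$. The number $q_v(S)$ is the average of $Q_{2\tau}(\cdot,S)$ over $v$. By (\ref{cells}), $Q_{2\tau}(x,S)\le2\theta_i$ for every $x\in v$. Now (\ref{star}) and Lemmas \ref{ExpansionLem} and \ref{FolnerLem} give
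$$\sum_v\sum_{S\in\mathcal S_v}t(v,S,S)\le\big(\log\tfrac1{2\theta_i}\big)^{-\gamma}+\frac{6\gamma}{\mu(\Omega)}\int_\Omega(2+D)\,d\mu\le\big(\log\tfrac1{2\theta_i}\big)^{-\gamma}+30\gamma$$
for every $\gamma\in(0,1]$.
\end{proof}

\subsection{Proof of Theorem \ref{CodimThm}}
By Lemma \ref{SystemLem}, Proposition \ref{CutProp} applies to the system just constructed. Let $\Gamma'$, $H$ and $B$ be as in that proposition. The indicator function of $B$ is a non-zero element of $L^2(H\backslash X,\mu)$.

Multiplication by $\phi$ is an isometry from this space onto $L^2(H\backslash X,\vol)$. It conjugates $Q_s$ to $\exp(\lambda s)$ times the heat semigroup of $H\backslash X$, and that semigroup has norm $\exp(-s\lambda_0(H\backslash X))$. Hence
$$\exp(-C)\le\frac{e_H(B\times B)}{m_H(B)}\le\frac{\langle Q_{2\tau}\one_B,\one_B\rangle}{\langle\one_B,\one_B\rangle}\le\exp\big(-2\tau(\lambda_0(H\backslash X)-\lambda)\big).$$
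By the choice (\ref{tau}) of $\tau$,
$$\lambda_0(H\backslash X)\le\lambda+C\big(K+\sqrt{K\lambda}\big)\le\big(\sqrt\lambda+C\sqrt K\big)^2.$$
This proves Theorem \ref{CodimThm}. \qed

\subsection{Proof of Theorem \ref{SpectralThm}}
We need the following fact, due to Sageev \cite{Sageev}. We recall its short proof.

\begin{lem}\label{SageevLem}
Let a finitely generated group $\Gamma'$ act on a CAT(0) cube complex of finite dimension $k$ without a global fixed point. Then the stabilizer of some half-space has codimension one in $\Gamma'$.
\end{lem}

\begin{proof}
Fix a vertex $x$ and a finite symmetric generating set $F$. The orbit $\Gamma'x$ is unbounded, since otherwise its circumcenter would be fixed. Only finitely many half-spaces separate $x$ from a point of $Fx$. Every half-space that separates two points of $\Gamma'x$ is a translate of one of these.

So if $gx$ is far enough from $x$, there are $k+1$ half-spaces in a single orbit that contain $gx$ but not $x$. Their hyperplanes cannot pairwise cross, so two of them are nested. This gives a half-space $\mathfrak h$ and an element $a\in\Gamma'$ with $a\mathfrak h\subsetneq\mathfrak h$. The half-spaces $a^j\mathfrak h$ are strictly nested. Thus $a^jx$ lies arbitrarily deep in $\mathfrak h$ as $j\to+\infty$, and arbitrarily deep in its complement as $j\to-\infty$.

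Let $H$ be the stabilizer of $\mathfrak h$ in $\Gamma'$, and color $g\in\Gamma'$ according to whether $gx\in\mathfrak h$. Depth is $H$-invariant, so each color has infinitely many $H$-orbits. If an edge $(g,gf)$ of the Cayley graph is bichromatic, then $g^{-1}\mathfrak h$ separates $x$ from $fx$. This leaves finitely many possibilities for the coset $Hg$. Hence $H$ has codimension one.
\end{proof}

We prove Assertion (1) by induction on $k$. By (\ref{amenable}), it suffices to find a subgroup that fixes a point and satisfies the inequality. If $k=0$, the complex is a point and we take $\Gamma$ itself.

Let $k\ge1$, and let $\Gamma'$ be given by Theorem \ref{CodimThm}. If $\Gamma'$ fixes a point, we are done. Otherwise, Lemma \ref{SageevLem} and Theorem \ref{CodimThm} give a subgroup $H_1$ that preserves a hyperplane and satisfies
$$\sqrt{\lambda_0(H_1\backslash X)}\le\sqrt{\lambda_0(\Gamma\backslash X)}+C\sqrt K.$$
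The hyperplane is a CAT(0) cube complex of dimension at most $k-1$. The induction hypothesis, applied to the action of $H_1$ on it, completes the proof of Assertion (1).

For Assertion (2), we may replace $\Gamma$ by a co-amenable subgroup, by (\ref{amenable}). So we may assume that the group $H$ given by Assertion (1) is amenable. Then $\lambda_0(H\backslash X)=\lambda_0(X)$, again by (\ref{amenable}). \qed

\section{Growth gaps}\label{SecGrowth}

\subsection{Proof of Theorem \ref{GapThm}}
Let $X\in\mathbf{Sym}$. Then $\Ric=-\frac12$, so we may take $K=1$. We have $h=2|\rho|$, where $\rho$ is half the sum of the positive restricted roots, counted with multiplicity. Leuzinger \cite{Leu2} proved that every discrete torsion-free subgroup $\Gamma<\isom_0(X)$ satisfies
\begin{equation}\label{leuzinger}
\lambda_0(\Gamma\backslash X)\le h^2/4-\sigma(\Gamma)^2,\qquad\text{where }\sigma(\Gamma)=\max\{\omega(\Gamma)-h/2,\ 0\}.
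\end{equation}
In rank one this is an equality, the Elstrodt--Patterson--Sullivan--Corlette formula \cite{Sul,Corlette}.

Let $\Gamma\in\mathcal C_k$. By Theorem \ref{SpectralThm} and $\lambda_0(\Gamma\backslash X)\le h^2/4$,
$$\frac{h^2}4-\lambda_0(\Gamma\backslash X)=\Big(\frac h2-\sqrt{\lambda_0(\Gamma\backslash X)}\Big)\Big(\frac h2+\sqrt{\lambda_0(\Gamma\backslash X)}\Big)\le Ckh.$$
With (\ref{leuzinger}), this gives $\omega(\Gamma)\le h/2+\sqrt{Ckh}$. The last inequality of the theorem follows from the next claim.

\begin{claim}
We have $h^2\ge\frac14\dim X$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ be an Iwasawa decomposition of the Lie algebra of $\isom_0(X)$. Let $\mathfrak m$ be the centralizer of $\mathfrak a$ in $\mathfrak k$, and let $\mathfrak t\subset\mathfrak m$ be maximal abelian. Order the roots of $\mathfrak g_{\mathbb C}$ on $\mathfrak a\oplus i\mathfrak t$ compatibly with the restricted roots. Their half-sum is then the orthogonal sum $\rho+\rho_{\mathfrak m}$, where $\rho_{\mathfrak m}$ is the half-sum for $\mathfrak m$.

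The Freudenthal--de Vries formula gives $|\rho|^2+|\rho_{\mathfrak m}|^2=\frac1{24}\dim\mathfrak g$. On $i\mathfrak t$ the Killing form of $\mathfrak g$ dominates that of $\mathfrak m$. So the same formula for $[\mathfrak m,\mathfrak m]$ gives $|\rho_{\mathfrak m}|^2\le\frac1{24}\dim\mathfrak m$. Since $\dim\mathfrak n\ge\dim\mathfrak a$,
$$6h^2=24|\rho|^2\ge\dim\mathfrak g-\dim\mathfrak m=\dim\mathfrak a+2\dim\mathfrak n\ge\tfrac32\dim X.$$
This proves the claim, and with it Theorem \ref{GapThm}.
\end{proof}

\subsection{Some applications}

\begin{proof}[Proof of Corollary \ref{AmalgamCor}]
Apply Theorem \ref{SpectralThm}(1) to the Bass--Serre tree. Every point stabilizer is conjugate into $\Gamma_1$ or $\Gamma_2$. So by (\ref{amenable}), for some $i\in\{1,2\}$,
$$\sqrt{\lambda_0(\Gamma_i\backslash X)}\le\sqrt{\lambda_0(\Gamma\backslash X)}+C.$$
Both square roots are at most $h/2$, so $\lambda_0(\Gamma_i\backslash X)-\lambda_0(\Gamma\backslash X)\le Ch$. Equality in (\ref{leuzinger}) now gives $\sigma(\Gamma)^2\le\sigma(\Gamma_i)^2+Ch$. Hence $\sigma(\Gamma)\le\sigma(\Gamma_i)+\sqrt{Ch}$.
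\end{proof}

For the last corollary we use the quantitative amenability criterion of Coulon, Dougall, Schapira and Tapie \cite{CDST}, which extends work of Coulon, Dal'Bo and Sambusetti \cite{CDS}. We state only the case that we need.

\begin{thm}[\cite{CDST}]\label{CDSTThm}
Let a non-elementary group $G$ act properly and cocompactly on a proper geodesic Gromov-hyperbolic space. For every finite set $F\subset G$ and every $\varepsilon>0$, there is $\eta>0$ with the following property. If $\Gamma<G$ has $\omega(\Gamma)>\omega(G)-\eta$, then $\ell^2(\Gamma\backslash G)$ contains a unit vector that each element of $F$ moves by less than $\varepsilon$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{NegCor}]
Let $X$ be the universal cover of the manifold. Then $\Ric\ge-(n-1)b^2$, and $\lambda_0(X)\ge(n-1)^2/4$ by McKean's inequality \cite{McKean}. By Theorem \ref{SpectralThm}, every subgroup $\Gamma\in\mathcal C_k$ of $G$ satisfies
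\begin{equation}\label{uniformgap}
\sqrt{\lambda_0(\Gamma\backslash X)}\ge\frac{n-1}2-Ckb\sqrt{n-1}>0.
\end{equation}

Choose $\chi\in C_c^\infty(X)$ with $\sum_{g\in G}\chi(g^{-1}x)=1$, and a relatively compact fundamental domain $\mathcal D$ for $G$. Let $F$ be the finite set of $f\in G$ for which $f\cdot\operatorname{supp}\chi$ meets the closure of $\mathcal D$. Suppose that each element of $F$ moves a unit vector $a\in\ell^2(\Gamma\backslash G)$ by less than $\varepsilon$. The function $u(x)=\sum_ga(\Gamma g)\chi(g^{-1}x)$ is $\Gamma$-invariant, and for $x$ near $\mathcal D$ we have
$$u(gx)=a(\Gamma g)+\sum_{f\in F}\big(a(\Gamma gf)-a(\Gamma g)\big)\chi(f^{-1}x).$$
Thus on $\Gamma\backslash X$ we have $\|\nabla u\|_2=O(\varepsilon)$ and $\|u\|_2=\vol(\mathcal D)^{1/2}+O(\varepsilon)$, with constants independent of $\Gamma$. For a sufficiently small $\varepsilon$, again independent of $\Gamma$, this contradicts (\ref{uniformgap}).

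The group $G$ is hyperbolic, so every proper geodesic space on which it acts properly and cocompactly is Gromov-hyperbolic. Theorem \ref{CDSTThm}, applied with this $F$ and $\varepsilon$, gives $\eta>0$ such that $\omega(\Gamma)\le\omega(G)-\eta$ for all subgroups $\Gamma\in\mathcal C_k$ of $G$.
\end{proof}

\end{document}
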